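\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
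\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\red}{red}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The Heegner point main conjecture on Shimura curves without residual hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R23 (Primary); 11G18, 11F33 (Secondary)}
\keywords{Iwasawa theory, Heegner points, Shimura curves, Eisenstein primes}

\begin{abstract}
Let $E/\Q$ be an elliptic curve of conductor $N$, let $p$ be an odd prime of good ordinary reduction, and let $K$ be an imaginary quadratic field of discriminant prime to $Np$ satisfying the generalized Heegner hypothesis. We prove the main conjecture for the Heegner points coming from the associated Shimura curve, with no assumption on $E[p]$.

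When $E[p]$ is reducible and the Shimura curve is not a modular curve, the usual formulation of the conjecture is false, and we find the factor that corrects it. We also compute the anticyclotomic $\mu$-invariant, which can be arbitrarily large.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Heegner point main conjecture}

Fix an elliptic curve $E/\Q$ of conductor $N$, an odd prime $p$ of good ordinary reduction, and an imaginary quadratic field $K$ whose discriminant $D_K$ is coprime to $Np$. Factor $N=N^+N^-$, the primes of $N^+$ being split and those of $N^-$ inert in $K$. Our only further assumption is the generalized Heegner hypothesis:
\begin{equation}\label{Heeg}
\textrm{$N^-$ is squarefree and has an even number of prime factors.}\tag{Heeg}
\end{equation}
There is then a nonzero homomorphism $\pi:J_{N^+,N^-}\to E$ from the Jacobian of the Shimura curve $X_{N^+,N^-}$ of discriminant $N^-$ and level $N^+$.

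Let $K_\infty=\bigcup K_n$ be the anticyclotomic $\Z_p$-extension, $\Lambda$ its Iwasawa algebra, and $\iota$ the involution of $\Lambda$ inverting group elements. Write $X_\infty$ for the Pontryagin dual of $\Sel_{p^\infty}(E/K_\infty)$, and $S_\infty$ for the inverse limit of the compact $p$-adic Selmer groups of $E/K_n$. The images under $\pi$ of the CM points of $p$-power conductor define a class $\kappa_\infty\in S_\infty\otimes\Q_p$. If it has a denominator $p^a$, then $\Char(S_\infty/\Lambda\kappa_\infty)$ means $p^{-a}\Char(S_\infty/\Lambda p^a\kappa_\infty)$. The following conjecture goes back to Perrin-Riou \cite{PR} for $N^-=1$ and to Howard \cite{Ho2} in general. We give it in the form of \cite[Conj.~1.1]{BCK}, where $p>3$ and $D_K\neq-3$ is odd.

\begin{conj}[{\bf Heegner point main conjecture}]\label{conj}
The module $S_\infty$ has rank one, $X_\infty$ is pseudo-isomorphic to $\Lambda\oplus M_\infty\oplus M_\infty$ for a torsion module $M_\infty$ with $\iota$-invariant characteristic ideal, and
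\[
\Char(M_\infty)=\Char(S_\infty/\Lambda\kappa_\infty).
\]
\end{conj}

Cornut and Vatsal \cite{Cor,CV2} proved that $\kappa_\infty\neq0$. For large Galois image, Howard \cite{Ho1,Ho2} obtained the upper bound on $M_\infty$, following Bertolini \cite{Ber}. The first cases of equality are due to Wan \cite{Wan} and Castella \cite{Cas}. Burungale, Castella and Kim \cite[Thm.~A]{BCK} proved the conjecture when $p>3$ is non-anomalous and the representation on $E[p]$ is surjective and satisfies certain ramification conditions; see also \cite{BLV}.

More is known when $p$ splits in $K$. For irreducible $E[p]$ there are the theorems of Sweeting \cite{Sw} and, for $N^-=1$, of Burungale--Castella--Skinner \cite{BCS} and Yan--Zhu \cite{YZ}. These give equality after inverting $p$, and integrally under a condition on the image. For reducible $E[p]$ there are the theorems of Castella--Grossi--Lee--Skinner \cite{CGLS}, Castella--Grossi--Skinner \cite{CGS} and Keller--Yin \cite{KY}. They use congruences with Eisenstein series and assume $N^-=1$.

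\subsection{Statement of the main results}

Choose a nonzero $\pi_0:J_0(N)\to E$, with Manin constant $c_{\pi_0}$. Let $\Delta_E$ be the minimal discriminant of $E$, write $\deg\pi=\pi\circ\pi^\vee\in\Z$, and put
\[
\fc(\pi)=c_{\pi_0}^2\cdot\frac{\deg\pi}{\deg\pi_0}\cdot\prod_{\ell\mid N^-}\ord_\ell(\Delta_E)\in\Q^\times .
\]
This does not depend on $\pi_0$.

\begin{ThmA}
Let $p$ be an odd prime of good ordinary reduction for $E$, and let $K$ satisfy $(D_K,Np)=1$ and \eqref{Heeg}. Then $S_\infty$ has rank one, $X_\infty\sim\Lambda\oplus M_\infty\oplus M_\infty$ with $M_\infty$ torsion and $\Char(M_\infty)^\iota=\Char(M_\infty)$, and
\[
\fc(\pi)\cdot\Char(M_\infty)^2=\Char(S_\infty/\Lambda\kappa_\infty)^2 .
\]
\end{ThmA}

The prime $p$ may be split or inert, anomalous, Eisenstein or dihedral, and it may divide Tamagawa numbers or the class number. For $N^-=1$ we have $\fc(\pi)=c_\pi^2$, in agreement with Perrin-Riou's original formulation. Theorem~\ref{thm:main} gives the same result for non-CM newforms of weight two when $p>3$. We do not treat primes ramified in $K$.

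The second theorem determines the powers of $p$ in this equality. Put $F(E)=\ord_p(\fc(\pi)/\deg\pi)$. On an isogeny class, $F$ varies like the valuation of the area of the N\'eron period lattice times $\prod_{\ell\mid N^-}\ord_\ell(\Delta_E)$.

\begin{ThmB}
Keep the hypotheses of Theorem~A.
\begin{itemize}
\item[(i)] On the isogeny class of $E$, the function $F$ is maximal at a curve $E_*$ that is unique up to isogenies of degree prime to $p$. If $p^\delta$ is the $p$-part of the least degree of an isogeny $E_*\to E$, then
\[
2\mu(M_\infty)=F(E_*)-F(E)-\delta .
\]
\item[(ii)] Suppose that no Jordan--H\"older factor of $E[p]$ is trivial. Then the optimal quotient of $J_{N^+,N^-}$ in the class can be taken as $E_*$, and $\fc(\pi)$ is a $p$-adic unit for the quotient map $\pi$.
\end{itemize}
In particular, Conjecture~\ref{conj} holds as stated whenever $E[p]$ is irreducible and $\pi$ is not divisible by $p$.
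\end{ThmB}

The last assertion contains \cite[Thm.~A]{BCK}. Part (ii) extends the $p$-part of the degree formula of Ribet and Takahashi \cite{RT} to the Eisenstein primes that it covers. At Eisenstein primes the factor $\fc(\pi)$ cannot be dropped, or replaced by a Manin constant.

\begin{ex}
Let $t$ be a product of $2k>0$ distinct primes with $5\nmid t(t^2-11t-1)$, and let
\[
E:\ y^2+(1-t)xy-ty=x^3-tx^2,\qquad \Delta=t^5(t^2-11t-1).
\]
The point $(0,0)$ has order $5$. Let $\phi:E\to E'$ be the quotient by it. This isogeny is \'etale at $5$, and $\ord_\ell(\Delta_{E'})=1$ for $\ell\mid t$. Take $p=5$ and any $K$ with $N^-=t$, for instance $t=6$ and $K=\Q(\sqrt{-43})$. Then $\ord_5\fc(\phi\circ\pi)=\ord_5\fc(\pi)-2k$. So Conjecture~\ref{conj} fails for at least one of $\pi$ and $\phi\circ\pi$, although they pull back N\'eron differentials to the same form up to a $5$-adic unit. By Theorem~B, the invariant $\mu(M_\infty)$ of $E'$ is at least $k$.
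\end{ex}

\subsection{Outline of the proofs}

For a newform $f$, let $\cU(f,K)$ be the right side of Theorem~A divided by the left side. In \S\ref{sec:KS} we show that $\cU(f,K)\in\Lambda[1/p]$. This is Kolyvagin's argument as developed by Howard, run with the ultraproducts of primes introduced by Sweeting \cite{Sw}.

The main difficulty is the $\mu$-invariant of $\cU$, treated in \S\ref{sec:mu}. Cornut's proof that Heegner points are nonzero modulo $p$ needs Ihara's lemma, and for Shimura curves the known forms of that lemma exclude Eisenstein ideals. However, one auxiliary prime in a Chebotarev set is enough, and such a prime is supplied by a theorem of Prasad and Rapinchuk on the congruence subgroup problem. The nonvanishing forces the optimal quotient to maximize $F$. (Vatsal \cite{Va2} used CM points to locate optimal quotients of modular curves.) This in turn lets us carry out the Ribet--Takahashi comparison of degrees at an Eisenstein prime, for forms with a few auxiliary primes in their level.

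In \S\ref{sec:cong} we approximate $f$ by such a form $g$, arranging that several quadratic twists of $g$ have Selmer rank at most one. The construction follows Ramakrishna \cite{Ram} and Fakhruddin--Khare--Patrikis \cite{FKP}; such lifts were applied to Heegner points in \cite{Sw}. As in Greenberg--Vatsal \cite{GV}, the invariants of $\cU$ do not change.

In \S\ref{sec:proofs} we group four twists of $g$ into two pairs in two ways. The Gross--Zagier formula then equates two products of values of $\cU$. One product involves $(g,K)$. The other involves only modular curves and fields in which $p$ splits, where the equality is known after inverting $p$ (Theorem~\ref{thm:split}). That theorem is our only source of lower bounds for Selmer groups. For $p>3$, with $E[p]$ irreducible or $a_p\not\equiv\pm1\pmod p$, the cases we need are in \cite{BCS,CGS}. The other cases use \cite{KY,YZ}, and \cite{Sw} for general newforms, which we cite in their arXiv versions.

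\section{Selmer groups and parametrizations}\label{sec:Sel}

Fix an odd prime $p$ and embeddings of $\overline{\Q}$ into $\overline{\Q}_p$ and $\mathbf{C}$. Let $\Phi/\Q_p$ be a finite extension, with integers $\cO$, uniformizer $\varpi$, residue field $\F$ and normalized valuation $\val$. Let $\epsilon$ be the cyclotomic character and $\tau$ complex conjugation. Frobenius elements are arithmetic. Fix $\sigma_p$ in the inertia group at $p$ such that $u=\epsilon(\sigma_p)$ topologically generates $\Z_p^\times$.

\subsection{Forms and lattices}

A \emph{form} is a newform $f=\sum a_nq^n\in S_2(\Gamma_0(N))$ with $p\nmid N$, coefficients in $\cO$, and $a_p\in\cO^\times$. Let $P_\ell(f,X)$ be its Euler polynomial at $\ell$, and $\alpha$ the unit root at $p$. Let $(\rho,V)$ be its Galois representation over $\Phi$, with determinant $\epsilon$. A \emph{lattice} is a $G_\Q$-stable $\cO$-lattice $T\subset V$.

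For $\ell\Vert N$ let $\sigma_\ell$ lift a generator of tame inertia. For $\ell=p$ or $\ell\Vert N$ put $\cN_\ell=\sigma_\ell-1$ and $T_\ell^+=T\cap\cN_\ell V$, a line in $T$. For $\ell\Vert N$ define $c_\ell(T)$ by $\cN_\ell T=\varpi^{c_\ell(T)}T_\ell^+$. For the Tate module of $E$ this is $\ord_p\ord_\ell(\Delta_E)$.

The eigenvalues $u$ and $1$ of $\sigma_p$ are distinct modulo $\varpi$. If $w_1,w_2$ are corresponding eigenvectors, every lattice therefore has the shape $\varpi^a\cO w_1\oplus\varpi^b\cO w_2$. The homothety classes of lattices are indexed by $s=b-a$, which runs over a finite interval. Writing $\cN_\ell$ as a multiple of $x\mapsto\det(x,w)w$ shows that
\begin{equation}\label{eq:concave}
c_\ell(T)=\min(x_\ell+s,\,y_\ell-s)
\end{equation}
for constants $x_\ell,y_\ell$, one of which may be infinite.

\subsection{Parametrizations}

Let $D$ be a product of an even number of primes exactly dividing $N$, and let $H^D=T_pJ_{N/D,D}\otimes\cO$. A \emph{parametrization} is a nonzero $G_\Q$-map $\pi^D:H^D\to V$. It is Hecke equivariant and unique up to a scalar. Give $T$ a perfect alternating pairing, and let $\deg_T\pi^D\in\Phi^\times$ be the composite of $\pi^D$ with its adjoint. We write $\beta_d$ for the usual degeneracy maps between Shimura curves.

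For $\ell\Vert N$ let $H_\ell^+\subset H^D$ be the toric part at $\ell$, and let $H_p^+$ be the multiplicative part at $p$. Put $Y_\ell^D=\Hom(H_\ell^+,\cO)$. After choosing a generator of $T_\ell^+$, the restriction of $\pi^D$ to $H_\ell^+$ is a vector $e_\ell(\pi^D)\in Y_\ell^D\otimes\Phi$, which spans the $f$-eigenspace. We use three standard facts.

\begin{itemize}
\item[(P1)] For $\ell\Vert N$, the monodromy pairing on $Y_\ell^D$ satisfies
\[
\val\langle e_\ell(\pi^D),e_\ell(\pi^D)\rangle=\val(\deg_T\pi^D)+c_\ell(T).
\]
Indeed, this pairing describes $\cN_\ell$ on $H^D$, and $\pi^D$ commutes with $\cN_\ell$.
\item[(P2)] If $\ell,\ell'\Vert N$ are distinct and prime to $D$, there is a Hecke equivariant isometric embedding $Y_\ell^{D\ell\ell'}\hookrightarrow Y_{\ell'}^D$ with torsion-free cokernel (\cite[\S4]{Ri1}, \cite{RT}). It comes from the adelic description of the singular points of both special fibres by the definite quaternion algebra of discriminant $D\ell'$. It therefore commutes with degeneracy maps at other primes.
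\item[(P3)] Over the completed maximal unramified extension of $\cO$, the module $Y_p^1$ is functorially the cotangent space of the multiplicative part of $J_0(N)[p^\infty]$. This is the module of ordinary cusp forms with integral $q$-expansion.
\end{itemize}

Define $m_T(\pi^1)$ by $\pi^1(H_p^+)=\varpi^{m_T(\pi^1)}T_p^+$. By (P3), this is the valuation of the Manin constant. It vanishes for $T=\pi^1(H^1)$, because $\cN_p$ maps the ordinary part of $H^1$ onto $H_p^+$ and maps $T$ onto $T_p^+$. For any product $\Delta$ of primes exactly dividing $N$, put
\[
F_\Delta(T)=2m_T(\pi^1)-\val(\deg_T\pi^1)+\sum_{\ell\mid\Delta}c_\ell(T),
\qquad
\fc_T(\pi^D)=\varpi^{F_D(T)}\deg_T\pi^D .
\]
Up to a constant, $F_1(T)=s$. By \eqref{eq:concave}, each $F_\Delta$ is a concave function of $s$.

\subsection{Heegner classes}

A \emph{pair} $(f,K)$ consists of a form and an imaginary quadratic field satisfying $(D_K,Np)=1$ and \eqref{Heeg}. Given a pair, write $H=H^{N^-}$ and $\pi=\pi^{N^-}$. Let $\gamma$ generate $\Gamma=\Gal(K_\infty/K)$, and put $\Lambda=\cO[[\Gamma]]$ and $\bT=T\otimes\Lambda$. Here $G_K$ acts on $\Lambda$ by the inverse $\Psi$ of the tautological character.

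Let $L$ be the compositum of $K_\infty$ and the splitting field of $T$. Inertia at a prime dividing $D_K$ acts trivially on $T$ and contains an element inverting $\Gamma$. Taking commutators with this element gives
\begin{equation}\label{eq:product}
\Gal(L/K)=\rho(G_\Q)\times\Gamma .
\end{equation}

For $c$ prime to $N$, let $x_c\in X_{N^+,N^-}(K[c])$ be the standard CM points over the ring class fields. Let $\mathsf t$ be a Hecke operator of degree zero whose eigenvalue $\mathsf t(f)$ is nonzero, such as $T_r-r-1$. Apply $\pi$ to the Kummer class of $\mathsf t x_c$ and divide by $\mathsf t(f)$. The result $y_c\in\rH^1(K[c],V)$ is independent of $\mathsf t$. For $n$ prime to $Np$, the norm-compatible classes $\alpha^{-k}(y_{np^k}-\alpha^{-1}y_{np^{k-1}})$ define
\[
z[n]\in\rH^1(K[np],\bT)\otimes\Phi,\qquad \kappa=\mathrm{cor}_{K[p]/K}\,z[1].
\]
By \cite{CV2}, $\kappa$ is not $\Lambda$-torsion. We say that the Heegner classes are \emph{integral} if $\pi(H)\subset\mathsf t(f)T$ for some $\mathsf t$. The construction then takes place with coefficients in $T$. For an inert prime $\ell\nmid Nnp$ and a place $w\mid\ell$, one has (see \cite[\S4]{Ne2})
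\begin{equation}\label{eq:ES}
\mathrm{cor}\,z[n\ell]=a_\ell z[n],\qquad
\loc_wz[n\ell]=\Fr_\ell\loc_wz[n]\quad\textrm{in }\bT/(\Fr_\ell^2-1)\bT,
\end{equation}
where $\Fr_\ell$ acts on the factor $T$.

\subsection{Selmer complexes}\label{ss:complex}

Let $C$ be the Selmer complex of $\bT$, in the sense of \cite{Ne1}, for the local conditions
\[
U_v=\mathrm{R}\Gamma(K_v,T_p^+\otimes\Lambda)\quad(v\mid p),\qquad
U_v=\rH^1(K_v,\bT)[-1]\quad(v\nmid p).
\]
At $v\nmid Np$ this is the unramified condition. The complex $C$ is perfect. Put $S=\rH^1(C)$ and $X=\rH^2(C)$. By global duality these agree, up to finite modules, with the compact ordinary Selmer group and the dual of the discrete one in \cite[\S2.1]{BCK}. For an elliptic curve they thus agree with $S_\infty$ and $X_\infty$ at every height one prime.

Let $\fP\subset\Lambda$ be a height one prime, with local ring $A$ and residue field $k$. For $v\nmid p$ the groups $\rH^i(K_v,\bT)$ are torsion and vanish unless $i=1,2$. Hence $U_v\otimes A$ is its own orthogonal complement, and the null-homotopy expressing this is unique for degree reasons. Global duality, composed with $\tau$, gives an $A$-linear isomorphism
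\begin{equation}\label{eq:dual}
C\otimes A\simeq\mathrm{RHom}_A(C\otimes A,A)[-3].
\end{equation}
By \eqref{eq:product}, $\bT\otimes k$ has no $G_K$-invariants. Since $\alpha$ is not a root of unity, $(T/T_p^+)\otimes k(\Psi)$ has no local invariants above $p$. So $C\otimes A$ is represented by free modules of equal rank in degrees $1$ and $2$, and $\rH^1(C\otimes k)$ injects into $\rH^1(K,\bT\otimes k)$.

The linking form on $X_{\tors}\otimes A$ defined by \eqref{eq:dual} is perfect and alternating: it is the skew-Hermitian Cassels--Tate form of \cite[Ch.~10]{Ne1} composed with the $\iota$-linear involution $\tau$ (compare \cite[\S1.4]{Ho1}). Therefore
\begin{equation}\label{eq:MM}
X_{\tors}\sim M\oplus M,\qquad \Char(M)^\iota=\Char(M).
\end{equation}

For $v\nmid p$ let $\cE_v$ generate $\Char\rH^2(K_v,\bT)$. If $v\nmid N^-$, local duality shows that $\cE_v$ is the Euler factor at $v$. In particular $\cE_v=P_\ell(f,\ell^{-1}\Psi(\Fr_v))\notin(\varpi)$ when $v\mid\ell$ is split.

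If $v=\ell\mid N^-$, then $\Psi$ is trivial at $v$, and $T$ is locally a ramified extension of $\cO$ by $\cO(1)$. The group $\rH^1(K_v,T)$ is finite and $\rH^1(K_v,\cO)$ is torsion-free. So $\rH^1(K_v,T)$ is the quotient of $\rH^1(K_v,\cO(1))$ by the extension class. It has the same length as $\rH^2(K_v,T)$, whence
\begin{equation}\label{eq:Einert}
\cE_v=\varpi^{c_\ell(T)}(1-\ell^{-2}).
\end{equation}
It also follows that the derived reduction of $U_v$ modulo $\varpi$ consists of all of $\rH^0$ and the image of $\rH^1(K_v,T_\ell^+\otimes\Lambda/\varpi)$. This depends only on $T/\varpi$ and its line $T_\ell^+/\varpi$.

\section{The Kolyvagin system bound}\label{sec:KS}

\begin{defn}
The class $\kappa$ is \emph{primitive in $T$} if it lies in $S\otimes\Lambda_{(\varpi)}$ and, for each simple quotient $W$ of $T$, has nonzero image in $\rH^1(K,W\otimes\Lambda)\otimes\Lambda_{(\varpi)}$.
\end{defn}

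\begin{thm}\label{thm:KS}
Let $(f,K)$ be a pair and $T$ a lattice. Then $S$ and $X$ have rank one, and:
\begin{itemize}
\item[(i)] $\Char(X_{\tors})$ divides $\Char(S/\Lambda\kappa)^2$ in $\Lambda[1/p]$;
\item[(ii)] if the Heegner classes are integral and $\kappa$ is primitive in $T$, then $\mu(X_{\tors})=0$.
\end{itemize}
\end{thm}

Rescaling $\pi$ does not affect (i), so in the proof we assume that the Heegner classes are integral.

\subsection{Limit primes}\label{ss:limit}

We use a version of the formalism of \cite{Sw}. Fix a non-principal ultrafilter on the positive integers; ``most $j$'' refers to it. Let $(R,\fm)$ be $\Lambda$ or $\cO$. Suppose given perfect complexes $C_j$ over $R/\fm^j$, in bounded degrees, with $\dim\rH^*(C_j\otimes\F)$ bounded. Choose minimal free representatives and bases. The ranks are constant for most $j$, and the differentials converge along the ultrafilter because $R$ is compact. The limit is a perfect complex over $R$ which, for each $i$, agrees with $C_j$ modulo $\fm^i$ for most $j$. Maps, homotopies and cocycles converge in the same way, so exact triangles and dualities pass to the limit.

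A \emph{limit prime} is a sequence of primes $\bl=(\ell_j)$ tending to infinity. The construction applies to Galois cohomology and to Selmer complexes when ramification is allowed at finitely many fixed primes and limit primes.

Suppose that the Galois group acts on the coefficients through a $p$-adic Lie quotient with kernel $G_L$, and put $\cH=\prod_jG_L$. A limit class $c$ of degree one is represented by cocycles $c_j$ modulo growing powers of $\fm$. The formula $c(h)=\lim c_j(h_j)$ defines a Galois equivariant homomorphism on $\cH$. If it vanishes, then for each $i$ most $c_j$ vanish on $G_L$ modulo $\fm^i$. The Lie quotient has only finitely many cocycles modulo $\fm^i$, so $c$ is inflated from it.

In our applications the coefficients are then extended to a field, and the Lie quotient has no cohomology. Either a central element acts by a scalar different from $1$, or the Lie algebra is reductive and acts semisimply without invariants. Thus \emph{a limit class is determined by its values on $\cH$}. Finally, given $g\in G_\Q$, $h\in\cH$ and finitely many limit classes, Chebotarev's theorem provides a limit prime ``with Frobenius $gh$''. This means that $\Fr_{\ell_j}=gh_j$ on a finite extension through which all the data of index $j$ factor.

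\subsection{Derived classes}

Consider limit primes with $\ell_j$ inert in $K$ and $\ell_j+1\equiv a_{\ell_j}\equiv0\pmod{p^j}$. The limit of the local groups $\rH^1$, localized at $\fP$, is a sum $H_f\oplus H_{tr}$ of two free $A$-modules of rank two. Here $H_f$ consists of the unramified classes and $H_{tr}$ of those that split over the ring class field of conductor $\ell_j$. Each is its own orthogonal complement \cite[\S1.1]{Ho1}.

For a finite set $\bn$ of such limit primes, modify $C$ by imposing at each $\bl\in\bn$ the condition given by $\rH^0$ and $H_{tr}$. Let $C(\bn)$ be the limit, localized at $\fP$. It has the properties listed with \eqref{eq:dual}. Write $S(\bn)$ and $X(\bn)$ for its cohomology, and put $\bar S(\bn)=\rH^1(C(\bn)\otimes k)$.

\begin{lem}\label{lem:derived}
There are classes $\kappa(\bn)\in S(\bn)$ with $\kappa(\emptyset)=\kappa$, and for each $\bl\notin\bn$ an isomorphism $H_f\simeq H_{tr}$ taking $\loc_{\bl}\kappa(\bn)$ to $\loc_{\bl}\kappa(\bn\bl)$.
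\end{lem}

\begin{proof}
We check that the usual construction needs no residual hypothesis. Fix $j$, and let $n$ be the product of the primes of index $j$ in $\bn$. For $\ell\mid n$ let $\sigma_\ell$ be an inertia element generating $\Gal(K[\ell p]/K[p])$, and put $\mathsf D_\ell=\sum_{i=1}^\ell i\sigma_\ell^i$. Let $\mathsf D_n$ be the product of these operators and of a sum of representatives for $\Gal(K[p]/K)$. By \eqref{eq:ES}, $\mathsf D_nz[n]$ is $G_K$-invariant modulo $p^j$. No open subgroup of $G_K$ has invariants in $\bT/p^j$, so this class descends uniquely to $\kappa_n\in\rH^1(K,\bT/p^j)$.

Above $p$, the Kummer classes map to the torsion subgroup of $\rH^1$ of $T/T_p^+$. These subgroups have bounded order along the tower, and corestriction on them is eventually multiplication by $p$. So $z[n]$ is ordinary. The same holds for $\kappa_n$, because $(T/T_p^+)\otimes\Lambda/p^j$ has no invariants under open subgroups of the decomposition group.

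A prime $v\mid N^-$ splits completely in $K[np]$, so $\loc_v\kappa_n$ lifts to $\rH^1(K_v,\bT)$. For $v\mid N^+$ the obstruction to such a lift lies in the finite module $\rH^2(K_v,\bT)[p^\infty]$. It is killed by a fixed element of $\Lambda\smallsetminus\fP$, which we invert at the end. At $\ell\mid n$ the class is transverse, since $\mathsf D_\ell$ acts on unramified local classes by $\ell(\ell+1)/2$. The $\kappa_n$ therefore have a limit $\kappa(\bn)\in S(\bn)$.

Now let $\ell\nmid n$, and let $Z,Z'$ be cocycles representing $\mathsf D_nz[n]$ and $\mathsf D_nz[n\ell]$. Write $\mathrm{cor}\,Z'-a_\ell Z=\partial b$ with $b\in\bT$. The identity $(\sigma_\ell-1)\mathsf D_\ell=\ell+1-\sum_{i=0}^\ell\sigma_\ell^i$ gives $\kappa_{n\ell}(\sigma_\ell)=-b$. At a Frobenius element $\phi$, acting as $\Fr_\ell^2$, we have
\[
(\phi-1)b=(\ell+1)Z'(\phi)-a_\ell Z(\phi).
\]
Now $(\ell+1)\Fr_\ell-a_\ell=\ell\,\Fr_\ell^{-1}(\phi-1)$, and $\phi-1$ is injective on $\bT$. So \eqref{eq:ES} yields $b\equiv-\Fr_\ell Z(\phi)\pmod{p^j}$. Hence $\kappa_{n\ell}(\sigma_\ell)=\Fr_\ell\kappa_n(\phi)$.
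\end{proof}

\begin{lem}\label{lem:cheb}
Suppose $\fP\neq(\gamma-1)$. Let $c,c'\in\bar S(\bn)$ be linearly independent, and assume that $c(\cH)$ spans $\bT\otimes k$. Then there is an $\bl$ such that $\loc_{\bl}c$ and $\loc_{\bl}c'$ form a basis of $H_f\otimes k$. For such an $\bl$, the group $\bar S(\bn\bl)$ is the kernel of $\loc_{\bl}$ on $\bar S(\bn)$.
\end{lem}

\begin{proof}
Let $B\subset(\bT\otimes k)^2$ be the span of the values $(c(h),c'(h))$. Suppose that the determinant vanishes on $B$. As the first projection is onto, $B$ is then the graph of an endomorphism preserving every line. So $c'$ is a multiple of $c$, which is excluded.

At a limit prime with Frobenius $\tau h$, the localizations are $(c,c')(\tau h\tau)+(c,c')(h)$. Conjugating $h$ by the element $(1,\gamma)$ of \eqref{eq:product} multiplies the two summands by the distinct scalars $\Psi(\gamma)^{\mp1}$. These sums therefore form an additive subgroup that spans $B$. A quadratic form vanishing on such a subgroup vanishes on $B$, so some $h$ gives a basis. The last claim follows from global reciprocity.
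\end{proof}

\subsection{Proof of Theorem~\ref{thm:KS}}

Let $\fP\neq(\varpi)$, and let $\eta$ be a uniformizer of $A$. We prove the following statement for every $\bn$; the case $\bn=\emptyset$ gives the ranks and (i).
\begin{itemize}
\item[$(*_{\bn})$] If $\kappa(\bn)=\eta^ax$ with $x\in S(\bn)\smallsetminus\eta S(\bn)$, then $S(\bn)$ has rank one and $\len X(\bn)_{\tors}\leqslant2a$.
\end{itemize}
Let $\bar x\neq0$ be the image of $x$ in $\bar S(\bn)$. We claim that $(*_{\bn\bl})$ implies $(*_{\bn})$ when $\loc_{\bl}\bar x\neq0$.

By Lemma~\ref{lem:derived}, $\kappa(\bn\bl)\neq0$. So $S(\bn\bl)=Ax'$, $\kappa(\bn\bl)=\eta^{a'}x'$, and $\loc_{\bl}x'$ is exactly divisible by $\eta^b$ with $b=a-a'$. Let $S'$ and $X'$ be the cohomology of the complex that allows all of $H_f\oplus H_{tr}$ at $\bl$. There are exact sequences
\[
0\to S(\bn)\to S'\to H_{tr}\to X(\bn)\to X'\to0,\qquad
0\to S(\bn\bl)\to S'\to H_f\to X(\bn\bl)\to X'\to0 .
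\]
In each, the map from the local term to $X(\cdot)/\tors=\Hom(S(\cdot),A)$ is the transpose of localization. The second sequence shows that $X'$ is torsion and $S'$ has rank two. Since $\loc_{\bl}x$ is indivisible, $S'=Ax\oplus Ax'$ and $S(\bn)=Ax$. The two sequences now give
\[
\len X(\bn)_{\tors}=\len X'+b,\qquad \len X(\bn\bl)_{\tors}=\len X'-b,
\]
which proves the claim.

We induct on $d=\dim\bar S(\bn)=\dim X(\bn)\otimes k$. If $d=1$, then $X(\bn)$ is free of rank one. Let $d\geqslant2$. The module $\bT\otimes k$ is absolutely irreducible by \eqref{eq:product}. So for $\fP\neq(\gamma-1)$, Lemma~\ref{lem:cheb} with $c=\bar x$ lowers $d$ by two.

For $\fP=(\gamma-1)$, decompose $\bar S(\bn)=\bar S^+\oplus\bar S^-$ under $\tau$. Pick $c^\pm\neq0$ in each nonzero eigenspace, taking the component of $\bar x$ when that is nonzero. At a limit prime with Frobenius $\tau h$, the class $c^\pm$ localizes to $(1\pm\tau)c^\pm(h)$. A group is not the union of two proper subgroups, so we can make these values nonzero. If both eigenspaces are nonzero, $d$ drops by two. If only one is, its dimension drops by one and the other acquires dimension at most one. Then either $d$ drops, or we are in the previous case. This completes the induction.

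For (ii) take $\fP=(\varpi)$. By primitivity, the values of $\bar\kappa$ on $\cH$ span $\bT\otimes k$. If $\dim\bar S(\emptyset)\geqslant2$, Lemma~\ref{lem:cheb} gives an $\bl$ with $\loc_{\bl}\bar\kappa\neq0$ and $\loc_{\bl}\bar S(\bl)=0$. This contradicts Lemma~\ref{lem:derived}. So $X\otimes A$ is free of rank one.\qed

\subsection{The defect}

Let $\cU(f,K)\in\Lambda[1/p]$ be a generator of the fractional ideal
\[
\fc_T(\pi)^{-1}\Char(S/\Lambda\kappa)^2\Char(X_{\tors})^{-1}.
\]
Our goal is to show that it is a unit. We specialize it by means of determinants, as in \cite{CS}. Let $\Sigma$ be a finite set of places prime to $p$, and let $C^\Sigma$ be the Selmer complex with no condition at $\Sigma$. Over the fraction field of $\Lambda$, \eqref{eq:dual} identifies $\det^{-1}C^\Sigma$ with $S\otimes S$. Under this identification
\begin{equation}\label{eq:det}
\Lambda\cdot(\kappa\otimes\kappa)=\fc_T(\pi)\,\cU(f,K)\prod_{v\in\Sigma}\cE_v^{-1}\cdot{\det}^{-1}C^\Sigma .
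\end{equation}
Determinants commute with base change. So \eqref{eq:det} may be reduced modulo $\fP$ whenever $X\otimes A$ is free, $\kappa\in S\otimes A$, and $\cE_v\notin\fP$ for $v\in\Sigma$.

\begin{lem}\label{lem:isog}
Up to units, $\cU(f,K)$ is independent of $\pi$ and $T$.
\end{lem}

\begin{proof}
Scaling $\pi$ or $T$ changes nothing. So let $T'\subset T$ have colength one. Only the prime $(\varpi)$ is affected. Let $e\in\{0,1\}$ be the colength of $T_p'^+$ in $T_p^+$, and put $c=\sum_{\ell\mid N^-}(c_\ell(T')-c_\ell(T))$. By the global and local Euler characteristic formulas and \eqref{eq:Einert}, the cone of the map of Selmer complexes has Euler characteristic
\[
\chi=-1+2(1-e)+c
\]
at $(\varpi)$. The perfect pairing on $T'$ is $\varpi^{-1}$ times that on $T$. By \eqref{eq:det} with $\Sigma=\emptyset$, passing to $T'$ adds $\chi-1=c-2e$ to the $\mu$-invariant of $\fc_T(\pi)\cU$. It adds the same amount to $\val\fc_T(\pi)$.
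\end{proof}

\section{$\mu$-invariants and degrees}\label{sec:mu}

\begin{defn}
Let $(f,K)$ be a pair.
\begin{itemize}
\item A lattice $T$ is \emph{distinguished} if $\kappa$ is primitive in $T$ and $\mu(X_{\tors})=0$.
\item The pair is \emph{regular} if $\bar\rho^{\,\mathrm{ss}}\not\simeq1\oplus\bar\epsilon$, or if there are primes $q_+,q_-\Vert N^+$ with $a_{q_\pm}=\pm1$ and $q_+\not\equiv1\pmod p$.
\item The pair is \emph{prepared} if such primes $q_\pm$ exist, and there are two further primes $q_1,q_2\Vert N^+$ not congruent to $1$ modulo $p$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:max}
Let $T$ be distinguished, and let $T'\supset T$ be a lattice with $T'/T$ cyclic of length $\delta$. Then the module $X_{\tors}$ formed with $T'$ has $\mu$-invariant $F_{N^-}(T)-F_{N^-}(T')-\delta$. In particular, the class of $T$ is the only one at which $F_{N^-}$ is maximal.
\end{lem}

\begin{proof}
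The quotient $W=T/(T\cap\varpi T')$ is nonzero. The inclusion $W\subset T'/\varpi$ induces an injection on $\rH^1(K,-\otimes\Lambda)$, since the groups $\rH^0$ vanish. So $\mu(S/\Lambda\kappa)=0$ for $T'$ as well as for $T$. We also have $\val\deg_{T'}\pi=\val\deg_T\pi+\delta$. Now apply Lemma~\ref{lem:isog}.
\end{proof}

\subsection{Nonvanishing modulo $\varpi$}

We need two theorems.

\begin{thm}[Cornut--Vatsal {\cite[Cor.~2.10 and \S3]{CV1}}]\label{thm:CV}
Let $\ell\neq p$ be inert in $K$. On a Shimura curve whose discriminant and Eichler level are prime to $\ell$, let $x_n'$ be CM points of conductor $p^n$ lying in one $p$-isogeny class. Let $\Xi\subset\Gal(K[p^\infty]/K)$ be a finite set whose elements are pairwise distinct modulo the Artin symbols of fractional ideals prime to $p$. Then for large $n$, every $\Xi$-tuple of supersingular points modulo $\ell$ equals $(\red(\nu gx'_n))_{\nu\in\Xi}$ for some $g\in\Gal(K[p^\infty]/K)$.
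\end{thm}

\begin{thm}[Prasad--Rapinchuk {\cite[Thm.~B]{PrR}}]\label{thm:CSP}
Let $\cR$ be an order in an indefinite quaternion algebra over $\Q$. Let $\mathcal P$ be a set of primes at which the algebra splits, containing all but finitely many of the primes with a given Frobenius class in some finite Galois extension of $\Q$. Then every subgroup of finite index in the norm one group $\cR[1/\ell:\ell\in\mathcal P]^1$ is a congruence subgroup.
\end{thm}

The theorem in \cite{PrR} assumes the Margulis--Platonov conjecture, which is known for these groups \cite{Mar}.

\begin{prop}\label{prop:prim}
If $(f,K)$ is regular, then $T=\pi(H)$ is distinguished.
\end{prop}

\begin{proof}
One of the operators $T_r-r-1$ or $U_{q_+}-q_+$ has a unit eigenvalue on $f$, so the Heegner classes are integral. By Theorem~\ref{thm:KS}(ii) it suffices to prove primitivity. Suppose that $\kappa$ has torsion image in the $\Lambda/\varpi$-module $\rH^1(K,W\otimes\Lambda)$, for a simple quotient $W$ of $T$. Let $\xi:H\to W$ be the projection. Let $\mathcal P$ be the set of all sufficiently large primes $\ell$ having a Frobenius element that acts as $\tau$ on $K$ and on $W$.

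\emph{Step 1.} Let $\ell\in\mathcal P$. The supersingular points modulo $\ell$ are rational over $\F_{\ell^2}$. The recipe that defines $y_c$, followed by evaluation at Frobenius, attaches to each of them an element $\varphi(x)\in W$. We claim that $\varphi$ is constant.

Let $G_0=\Gal(K[p^\infty]/K_\infty)$, a finite group. An ideal prime to $p$ whose Artin symbol lies in $G_0$ has a power generated by a rational number, so it equals its conjugate. These symbols therefore form the subgroup $G_1$ generated by the ramified primes. Let $\Xi$ represent $G_0/G_1$, and let $D_0$ be the product of the primes dividing $D_K$. The $p$-isogeny from $x_{p^n}$ to $x_{p^{n-1}}$ and the isogenies given by the ramified primes define a CM point $x'_n$ on $X_{N^+pD_0,N^-}$. On the supersingular points of this curve put
\[
\varphi'=\sum_{d\mid D_0}(\varphi\circ\beta_d-\alpha^{-1}\varphi\circ\beta_{dp}).
\]
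The prime of $K$ above $\ell$ splits completely in $K[p^\infty]$. So $\rH^1(K_\ell,W\otimes\Lambda)$ is free over $\Lambda/\varpi$, and the image of $\kappa$ in it is zero. The sum over $d$ computes the trace under $G_1$ up to a power of $2$. Hence
\[
\sum_{\nu\in\Xi}\varphi'(\red(\nu gx'_n))=0
\]
for all $g$ and all large $n$. By Theorem~\ref{thm:CV} we may vary one term and fix the others, so $\varphi'$ is constant.

We now remove the primes $r\mid pD_0$ one at a time, as in \cite{Va1}. Suppose that $\psi\circ\beta_1+a\psi\circ\beta_r$ is constant, with $a$ a unit and $\psi$ of level prime to $r$. Then $\psi$ takes equal values at vertices at distance two in the tree at $r$. By strong approximation for the definite quaternion algebra, $\psi$ is constant. The claim follows.

\emph{Step 2.} For $\ell\in\mathcal P$ we show that
\begin{equation}\label{eq:ihara}
\beta_\ell^*\xi=\tau\circ\beta_1^*\xi\quad\textrm{in }\rH^1(X_{N^+\ell,N^-}(\mathbf C),W).
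\end{equation}
The argument is Ihara's \cite{Iha}. The class $\xi$ defines an \'etale $W$-torsor $\mathcal Y$ on the smooth model of $X_{N^+,N^-}$ over $\Z_\ell^{\mathrm{ur}}$. By proper base change it suffices to check \eqref{eq:ihara} on the special fibre at level $N^+\ell$. This fibre consists of two copies of the curve of level $N^+$, glued at the supersingular points. On them $(\beta_1,\beta_\ell)$ equals $(1,\mathsf F)$ and $(\mathsf F,1)$, where $\mathsf F$ is the Frobenius morphism.

Choose an isomorphism $\mathsf F^*\mathcal Y\simeq\tau_*\mathcal Y$. It identifies the two sides of \eqref{eq:ihara} on the first component, and its inverse does so on the second. At a node $x$, the two identifications differ by the action of $\mathsf F^2$ on the fibre $\mathcal Y_x$. Up to sign and an additive constant, this action is $\varphi(x)$. It is independent of $x$ by Step~1, so the identifications glue after translating one of them.

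\emph{Step 3.} Let $\cR$ be the Eichler order defining $X_{N^+,N^-}$, and view $\xi$ as a nonzero homomorphism $\cR^1\to W$. For a finite set $P\subset\mathcal P$, the group $\cR[1/\ell:\ell\in P]^1$ acts on the product of the trees at $P$. By strong approximation, a single cube is a strict fundamental domain. So the group is the colimit of the stabilizers of the faces of this cube.

The vertex indexed by $I\subset P$ has stabilizer $\cR_I^1$, where $\cR_I$ is an oriented Eichler order conjugate to $\cR$ by an element of positive norm. Transport $\xi$ to $\cR_I^1$ and compose with $\tau^{|I|}$. By \eqref{eq:ihara} these homomorphisms agree on the stabilizers of edges. They therefore extend $\xi$ to the whole group, compatibly as $P$ grows. By Theorem~\ref{thm:CSP}, $\xi$ factors through $\prod_r\cR_r^1$.

Write $\xi=\xi'+\xi_p$, where $\xi_p$ is the component at $p$. The abelianization of $\mathrm{SL}_2(\Z_r)$ is an $r$-group, trivial for $r>3$. So $\xi'$ comes from the primes $r\mid N$, where it factors through the commutative quotient of $\cR_r$ by its radical. Its two pullbacks along a Hecke correspondence are then equal. Thus $T_r$ acts on $\xi'$ by $r+1$ for $r\nmid Np$, and $U_q$ acts by $q$ for $q\Vert N^+$.

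The component $\xi_p$ vanishes unless $p=3$. In that case conjugation by $\mathrm{GL}_2(\Z_3)$ multiplies it by the determinant. So $T_r$ acts on it by $r(r+1)\equiv r+1$, and $U_q$ by $q^2\equiv1$.

But $\xi$ has the eigenvalues of $f$. Hence $\bar\rho^{\,\mathrm{ss}}\simeq1\oplus\bar\epsilon$, and the primes $q_\pm$ exist by regularity. Then $q_+$ forces $\xi'=0$ and $q_-$ forces $\xi_p=0$, a contradiction.
\end{proof}

\subsection{The degree formula}

The next proof follows \cite{RT}, with auxiliary primes used as in \cite{Hel}. In the reducible case the optimal lattice moves with the discriminant, and Lemma~\ref{lem:max} controls this movement.

\begin{prop}\label{prop:RT}
If $(f,K)$ is prepared, then $\cU(f,K)\in\Lambda\smallsetminus\varpi\Lambda$.
\end{prop}

\begin{proof}
Let $D$ run over the divisors of $N^-q_1q_2$ with an even number of prime factors. Put $T_D=\pi^D(H^D)$ and $g_D=\val\fc_{T_D}(\pi^D)$. By Theorem~\ref{thm:KS} and Proposition~\ref{prop:prim}, we must show that $g_{N^-}=0$. We know that $g_1=0$.

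Each $D$ is the inert part of $N$ for some imaginary quadratic field of discriminant prime to $Np$, and the resulting pair is regular. By Proposition~\ref{prop:prim} and Lemma~\ref{lem:max}, $F_D$ has a strict maximum at $T_D$. Let $\ell\mid N^-q_1q_2$, and put $\Delta=D/\ell$ if $\ell\mid D$ and $\Delta=D\ell$ otherwise. Since $c_\ell$ has slopes $\pm1$ and $F_\Delta$ is concave, $F_\Delta(T_D)=\max F_\Delta$.

Define $j_\ell(D)$ by $\pi^D(H_\ell^+)=\varpi^{j_\ell(D)}(T_D)_\ell^+$. By (P1), the self-pairing of an indivisible $f$-eigenvector in $Y_\ell^D$ has valuation
\[
n_\ell(D)=g_D-F_D(T_D)+c_\ell(T_D)-2j_\ell(D).
\]

Suppose $\ell\nmid D$. Then $Y_\ell^D$ is the group of degree zero divisors on the supersingular points. The pairing is diagonal, with weights prime to $p$. (For $p=3$, the prime $q_+\equiv2\pmod 3$ in the level excludes automorphisms of order $3$.) So the component group $H_\ell^+/\cN_\ell H^D$ is a quotient of $\cO$, on which $U_{q_+}$ acts by its degree $q_+$. As $a_{q_+}\not\equiv q_+$, we get $\pi^D(H_\ell^+)=\cN_\ell T_D$, that is, $j_\ell(D)=c_\ell(T_D)$.

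Suppose $\ell\mid D$ and $\ell\not\equiv1\pmod p$. Frobenius acts on $H^D/H_\ell^+\simeq Y_\ell^D$ by $U_\ell$, and so on $T_D/\pi^D(H_\ell^+)$ by $a_\ell$. It acts on $(T_D)^+_\ell$ by $a_\ell\ell$. Hence $j_\ell(D)=0$.

In both cases $n_\ell(D)=g_D-\max F_\Delta$. By (P2) we have $n_\ell(D\ell\ell')=n_{\ell'}(D)$. So $g_{D\ell\ell'}=g_D$ whenever $\ell$ is $q_1$ or $q_2$. For $D\ell_1\ell_2\mid N^-$ it follows that
\[
g_{D\ell_1\ell_2}=g_{D\ell_1\ell_2q_1q_2}=g_{D\ell_1q_1}=g_D .
\]
By induction $g_{N^-}=0$.
\end{proof}

\section{Congruences}\label{sec:cong}

Fix a form $f$ of level $N$ and a lattice $T_0$. An \emph{$m$-approximation} to $f$ is a form $g$ of level $NQ$, with $Q$ squarefree and prime to $Np$, such that:
\begin{itemize}
\item $a_\ell(g)=a_\ell(f)$ for all $\ell\mid N$;
\item $\rho_g$ can be realized on $T_0$ so that $\rho_g\equiv\rho\pmod{\varpi^m}$.
\end{itemize}

\subsection{Comparison of defects}

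\begin{prop}\label{prop:compare}
Let $(f,K)$ be a pair, and let $m$ be large enough in terms of $(f,K)$ and $T_0$. Let $g$ be an $m$-approximation such that the primes of $Q$ split in $K$ and $(g,K)$ is regular. Then $(f,K)$ has a distinguished lattice, and $\cU(f,K)$ and $\cU(g,K)$ have the same $\mu$- and $\lambda$-invariants. If $N^-=1$ and $\bar\rho$ is irreducible, one may take $m=1$.
\end{prop}

\begin{proof}
Fix parametrizations $\pi^D$ of $f$ for the divisors $D$ of $N^-$ with an even number of prime factors. Write $\approx$ for congruence modulo $\varpi^{m-O(1)}$, with constants independent of $g$ and $Q$. For large $m$, every lattice for $f$ is one for $g$, with the same $c_\ell$ for $\ell\mid N^-$. For $\ell\mid pN^-$ we choose congruent generators of the two lines $T_\ell^+$. Let $H_Q^D$ be the analogue of $H^D$ at level $NQ$, and put
\[
\pi_Q^D=\pi^D\circ\prod_{q\mid Q}(\beta_1-a_q(g)\beta_q)_*:H_Q^D\to V .
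\]

\emph{Step 1.} We construct parametrizations $\pi_g^D\approx\pi_Q^D$ of $g$ such that $\val\fc_T(\pi_g^D)=\val\fc_T(\pi^D)$ for every lattice $T$ for $f$.

It is enough to have the congruence on $H_\ell^+$ for one $\ell\mid pN^-$. Indeed, $V$ is absolutely irreducible, so the two-sided ideal of $\cO[G_\Q]$ generated by $\cN_\ell$ contains an element $\theta$ with $\rho(\theta)=\varpi^c$ for some $c$. We have $\cN_\ell H_Q^D\subset H_\ell^+$, after passing to the ordinary part if $\ell=p$. By equivariance, $\rho_g(\theta)\pi_g^D\approx\rho(\theta)\pi_Q^D$, and we may divide by $\rho_g(\theta)$.

Let $D=1$. Under (P3), the vectors $e_p(\pi_g^1)$ and $e_p(\pi_Q^1)$ are multiples of $g$ and of
\[
f_Q=\prod_{q\mid Q}(1-a_q(g)qV_q)f,\qquad (V_qf)(z)=f(qz).
\]
The two multiples have valuations $m_T(\pi_g^1)$ and $m_T(\pi^1)$. For $q\mid Q$ we have
\begin{equation}\label{eq:euler}
P_q(f,X)\equiv P_q(g,X)\,(1-a_q(g)qX)\pmod{\varpi^m},
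\end{equation}
and the other Euler polynomials of $f$ and $g$ are congruent. So $f_Q\equiv g$, and both forms have first coefficient $1$. Indivisible vectors that span the same line modulo $\varpi^m$ after an unramified extension already do so over $\cO$. We can thus scale $\pi_g^1$ so that $e_p(\pi_g^1)\approx e_p(\pi_Q^1)$ and $m_T(\pi_g^1)=m_T(\pi^1)$.

To pass from $D$ to $D\ell\ell'$, use (P2) to write $e_\ell(\pi^{D\ell\ell'})=b\,e_{\ell'}(\pi^D)$ with $b\in\Phi^\times$. The maps $\pi_Q^{D\ell\ell'}$ and $\pi_Q^D$ satisfy the same relation. Normalize $\pi_g^{D\ell\ell'}$ by this relation too. The embedding in (P2) has torsion-free cokernel, so $e_\ell(\pi_g^{D\ell\ell'})\approx e_\ell(\pi_Q^{D\ell\ell'})$. By (P1), the ratio of the two degrees has the same valuation for $f$ and for $g$. This completes Step~1.

\emph{Step 2.} Now take $D=N^-$ and drop it from the notation. On CM points, $\beta_q$ differs from $\beta_1$ by the Frobenius of a prime $\mathfrak q\mid q$. So the Heegner class formed with $\pi_Q$ is $\mathcal Q\kappa_f$, where
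\[
\mathcal Q=\prod_{q\mid Q}\bigl(1-a_q(g)\Psi(\Fr_{\mathfrak q})\bigr)\notin(\varpi).
\]
Here we use $\mathsf t=T_r-r-1$, with $r\nmid NpQ$ chosen to minimize $\val\mathsf t(f)$. By Chebotarev's theorem this minimum does not depend on $Q$. Since $\kappa_f\neq0$, the lattice $T=\pi_Q(H_Q)$ has bounded index in $\pi(H)$. For large $m$, Step~1 and Nakayama's lemma give $T=\pi_g(H_Q)$, and
\begin{equation}\label{eq:kappacong}
\kappa_g\equiv\mathcal Q\kappa_f\quad\textrm{in }\rH^1(K,\bT/\varpi).
\end{equation}
The bounded denominator $\mathsf t(f)$ is harmless, because an injection of finite modules induces an injection on $\rH^1(K,-\otimes\Lambda)$.

\emph{Step 3.} Let $\Sigma$ be the set of places above $N^+Q$. By \S\ref{ss:complex}, the complexes $C^\Sigma$ of $f$ and $g$ have the same reduction modulo $\varpi$, compatibly with duality over the fraction field of $\Lambda/\varpi$. The lattice $T$ is distinguished for $g$ by Proposition~\ref{prop:prim}. With \eqref{eq:kappacong}, this shows that it is distinguished for $f$. Hence both defects have $\mu$-invariant $-\val\fc_T(\pi)$.

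Finally, reduce \eqref{eq:det} modulo $\varpi$ for both forms. By \eqref{eq:euler}, the products $\prod_{v\in\Sigma}\cE_v(f)$ and $\mathcal Q^2\prod_{v\in\Sigma}\cE_v(g)$ generate the same ideal of $\Lambda/\varpi$. So \eqref{eq:kappacong} gives the equality of $\lambda$-invariants.

If $N^-=1$ and $\bar\rho$ is irreducible, take $\pi(H)=T_0$. Then $c=0$ in Step~1, $\mathsf t(f)$ is a unit, and $T=T_0$. No power of $\varpi$ is lost, so $m=1$ suffices.
\end{proof}

\subsection{Level raising}

\begin{prop}\label{prop:raise}
Let $f$ be a form without complex multiplication, and let $\cK$ be a multiquadratic field unramified at the primes dividing $Np$. For every $m$ there is an $m$-approximation $g$ to $f$ such that:
\begin{itemize}
\item[(i)] every $q\mid Q$ splits in $\cK$ and satisfies $q\not\equiv1\pmod p$;
\item[(ii)] $a_q(g)=-1$ for one prime $q\mid Q$, and $a_q(g)=1$ for at least three;
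\item[(iii)] the ordinary Selmer group of $V_g\otimes\chi$ over $\Q$ has dimension at most one for every character $\chi$ of $\Gal(\cK/\Q)$.
\end{itemize}
\end{prop}

\begin{proof}
We may increase $m$. In this proof, $L$ is the compositum of $\cK$ and the splitting field of $T_0$. These two fields ramify at disjoint sets of primes, so $\rho(G_\cK)=\rho(G_\Q)$. Note that $\sigma_p\in G_\cK$. We use limit primes $\mathbf q$ that split in $\cK$, each carrying a sign $a_q$. The first has Frobenius acting as $\rho(\tau)$, and sign $-1$. The others have Frobenius $\sigma_ph$ with $h\in\cH$, and sign $+1$.

\emph{Step 1: Selmer groups.} Say that a lift of $T_0/\varpi$ has \emph{type $Q$} if it has determinant $\epsilon$, is unramified outside $NpQ$, is finite flat at $p$, and at each $q\mid Q$ is conjugate to
\[
\mathrm{unr}(a_q)\otimes\begin{pmatrix}\epsilon&*\\0&1\end{pmatrix}.
\]
The framed local problem at $p$ is formally smooth of relative dimension $4$ \cite[\S2.4.1]{CHT}. The one at $q$ is formally smooth of relative dimension $3$: the parameters are the two eigenlines of Frobenius and the entry $*$ of a tame generator.

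These problems define a Selmer complex for $\ad^0T_0$, with no condition at the primes dividing $N$. Its local condition at $v\mid pQ$ is the complex $[\ad^0\to Z_v]$, where $Z_v$ is the free module of tangent cocycles. Its $\rH^3$ vanishes by Poitou--Tate duality, because $N>1$. Its Euler characteristic is $0$, since the global term contributes $-2$ and the prime $p$ contributes $2$. Let $C_{\ad}$ be the limit. By purity $\rH^0(\Q_\ell,\ad^0V(1))=0$ for $\ell\mid N$. So $C_{\ad}\otimes\Phi$ has $\rH^1$ equal to a Selmer group $\Sel(\ad^0V)$, and $\rH^2$ dual to the dual Selmer group $\Sel(\ad^0V(1))$. These two groups have the same dimension.

For $T_0\otimes\chi$ use the ordinary condition at $p$, and no condition at the primes dividing $N\operatorname{disc}\cK$. At $q$ use all of $\rH^0$, together with $\rH^1$ of the eigenline on which Frobenius acts by $a_qq$. The limit $C_\chi$ is self-dual over $\Phi$. Let $\Sel(V\otimes\chi)=\rH^1(C_\chi\otimes\Phi)$.

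\emph{Step 2: choice of the primes.} Let $W$ be $V\otimes\chi$, $\ad^0V$ or $\ad^0V(1)$. It is absolutely irreducible, and $1$ and $u$ are simple eigenvalues of $\sigma_p$ on it. At a limit prime with Frobenius $\sigma_ph$, the local $\rH^1$ is therefore a plane. It is the sum of the unramified line $W/(\sigma_p-1)W$ and the line imposed in Step~1.

Choose a nonzero class $c_W$ in each nonzero $\Sel(W)$. Its localization is $c_W(\sigma_p)+c_W(h)$ in $W/(\sigma_p-1)W$, and the second term is a nonzero homomorphism of $h$. A group is not a finite union of cosets of subgroups of infinite index. So for some $h$ all these localizations are nonzero. Add this limit prime. By global reciprocity, each nonzero $\Sel(W)$ is replaced by the kernel of localization, so its dimension drops by one. Each zero $\Sel(W)$ acquires dimension at most one.

After enough steps, and at least three, all the dimensions are at most one. After at most one more step, the adjoint groups vanish as well. Then $\rH^2(C_{\ad})$ is killed by $\varpi^{k-1}$ for some $k$. Let $Q$ be the product of the chosen primes of index $j$. For most $j$, the representation $\rho$ has type $Q$ modulo $\varpi^{m+2k}$, and the Selmer complexes agree with their limits modulo this power.

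\emph{Step 3: lifting.} Let $n\geqslant m+2k$, and let $\rho_n$ be a representation of type $Q$ modulo $\varpi^n$ that is congruent to $\rho$ modulo $\varpi^{m+k}$. Consider the obstruction to lifting its reduction modulo $\varpi^{n+1-k}$ to a representation of type $Q$ modulo $\varpi^{n+1}$. It lies in $\rH^2(C_{\ad}/\varpi^k)$, and it is computed from a set-theoretic global lift and from local lifts of the required type.

We may choose all these lifts to lift $\rho_n$. The obstruction then comes from $\rH^2(C_{\ad}/\varpi)$ through multiplication by $\varpi^{k-1}$. As $\rH^3=0$, it lies in $\varpi^{k-1}\rH^2(C_{\ad}/\varpi^k)=0$. So there is a $\rho_{n+1}$ of type $Q$ congruent to $\rho_n$ modulo $\varpi^{n+1-k}$. These representations converge to a representation $\rho'\equiv\rho\pmod{\varpi^m}$ of type $Q$ over $\cO$.

For large $m$, $\rho'$ is irreducible. It has determinant $\epsilon$, it is ordinary and distinguished at $p$, and its reduction is reducible or modular. By Skinner--Wiles \cite{SW1,SW2}, it comes from a form $g$. The Weil bound shows that $\rho'$ is ramified at each $q\mid Q$. So $q$ exactly divides the level, and $a_q(g)=a_q$.

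Let $\ell\mid N$. The traces of inertia take only finitely many possible values in $\cO$, so they agree for $f$ and $g$ when $m$ is large. If $f$ has nonzero monodromy, so does $g$, since finite subgroups of $\mathrm{GL}_2(\cO)$ have bounded order. If not, then by purity the ratio of the eigenvalues of a Frobenius lift is not $\ell^{\pm1}$. This is an open condition, so $g$ has no monodromy either. Hence $g$ has level $NQ$, and $a_\ell(g)=a_\ell(f)$.

\emph{Step 4: ranks.} The group $\rH^1(C_\chi/\varpi^m)$ has length at most $m+O(1)$. At $q\mid Q$, every class with coefficients in the lattice of $\rho'\otimes\chi$ comes from its stable line, as in \S\ref{ss:complex}. So the Selmer group of this lattice, reduced modulo $\varpi^m$, embeds in $\rH^1(C_\chi/\varpi^m)$. For large $m$ its rank is at most one.
\end{proof}

\section{Proof of Theorems~A and B}\label{sec:proofs}

By Theorem~\ref{thm:KS} and \eqref{eq:MM}, Theorem~A is a special case of the following result.

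\begin{thm}\label{thm:main}
Let $(f,K)$ be a pair. Suppose that $f$ is attached to an elliptic curve, or that $p>3$ and $f$ has no complex multiplication. Then $\cU(f,K)\in\Lambda^\times$.
\end{thm}

We deduce it from the known split case.

\begin{thm}\label{thm:split}
Let $f$ be as in Theorem~\ref{thm:main}. Let $K'$ be an imaginary quadratic field of odd discriminant different from $-3$, in which all primes dividing $Np$ split. Then
\[
\Char(X_{\tors})=\Char(S/\Lambda\kappa)^2\quad\textrm{in }\Lambda[1/p],
\]
that is, $\lambda(\cU(f,K'))=0$.
\end{thm}

\begin{proof}
For reducible $\bar\rho$ this is \cite[Thm.~B]{KY}; for elliptic curves with $a_p\not\equiv1\pmod p$ it was proved earlier in \cite{CGLS,CGS}. Suppose that $\bar\rho$ is irreducible. It is then absolutely irreducible over $K'$, by oddness and \eqref{eq:product}. For elliptic curves and $p>3$ the result is \cite[Thm.~1.2.2(a)]{BCS}. For elliptic curves and $p=3$ it is the anticyclotomic consequence, drawn in \cite{YZ}, of Theorem~1.2 of that paper. For non-CM forms and $p>3$ it is \cite[Thm.~E]{Sw}.
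\end{proof}

\subsection{Four twists}

Choose a prime $r_1\equiv3\pmod4$, not dividing $3NpD_K$, such that the primes dividing $Np$ split in $\Q(\sqrt{-r_1})$. By Dirichlet's theorem there is a further prime $r_2\equiv1\pmod4$, not dividing $NpD_K$, such that:
\begin{itemize}
\item the primes dividing $Np$ split in $\Q(\sqrt{r_2})$;
\item the primes dividing $D_K$ split in $\Q(\sqrt{-r_1r_2})$;
\item $r_1$ splits in $\Q(\sqrt{D_Kr_2})$.
\end{itemize}
Put
\[
(d_0,d_1,d_2,d_3)=(1,\;D_K,\;-r_1,\;-D_Kr_1r_2),
\]
and let $\cK$ be the field generated by the $\sqrt{d_i}$. For a form $g$, let $g_i$ be its twist by the character of discriminant $d_i$. For $ij\in\{01,23,02,13\}$ put
\[
K_{ij}=\Q\bigl(\sqrt{d_j/d_i}\bigr),\qquad \cU_{ij}(g)=\cU(g_i,K_{ij}).
\]
Each $(f_i,K_{ij})$ is a pair, and $(f_0,K_{01})=(f,K)$. The pair indexed by $23$ has the same $N^-$ as $(f,K)$. The pairs indexed by $02$ and $13$ satisfy the hypotheses of Theorem~\ref{thm:split}. We write $\cU(\mathbf 1)$ for the value at the trivial character of $\Gamma$.

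\begin{prop}\label{prop:four}
Let $g$ be a form of level $NQ$, where the primes of $Q$ split in $\cK$, and assume condition {\rm(iii)} of Proposition~\ref{prop:raise}. If $\cU_{02}(g)$ and $\cU_{13}(g)$ do not vanish at $\mathbf 1$, then
\[
\val\cU_{01}(g)(\mathbf 1)+\val\cU_{23}(g)(\mathbf 1)=\val\cU_{02}(g)(\mathbf 1)+\val\cU_{13}(g)(\mathbf 1).
\]
\end{prop}

\begin{proof}
Let $\mathbb F$ be the Hecke field of $g$. Let $\mathcal A/\Q$ be an abelian variety attached to $g$ on which the integers of $\mathbb F$ act, and fix a polarization. Let $\omega$ be a differential on $\mathcal A$ with coefficients in $\mathbb F$ and with the eigenvalues of $g$. Scale it to generate the corresponding line of N\'eron differentials at our prime above $p$. The twists $\mathcal A_i$ inherit the polarization and the generators $\omega/\sqrt{d_i}$, since $p\nmid d_i$. We use their Tate modules $T_i$ as lattices.

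Choose $\pi_i\in\Hom(J_0(NQd_i^2),\mathcal A_i)\otimes\Q$ pulling $\omega/\sqrt{d_i}$ back to the differential $\omega_{g_i}$ of $g_i$. Then $m_{T_i}(\pi_i)=0$. For each pair $ij$ choose a nonzero map $\pi_{ij}$ from its Shimura Jacobian to $\mathcal A_i$, and let $y_{ij}\in\mathcal A_i(K_{ij})\otimes\Q$ be the trace of the CM point of conductor one. The polarization defines degrees in $\mathbb F^\times$ and an $\mathbb F$-quadratic height $\hat h$.

\emph{Ranks.} The Selmer group of $g_i$ over $K_{ij}$ is the sum of those of $g_i$ and $g_j$ over $\Q$. Its dimension is at most two, and it is odd by \eqref{eq:MM}. So it is one, and $X$ is free at $(\gamma-1)$. Let $\alpha_i$ be the unit root of $g_i$. The norm relations show that, up to a unit,
\begin{equation}\label{eq:bottom}
\kappa(\mathbf 1)=(1-\alpha_i^{-1})(1-\alpha_j^{-1})\,y_{ij},
\end{equation}
whether $p$ is split or inert. Hence $y_{02}$ and $y_{13}$ are nonzero.

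Put $\|\omega_{g_i}\|^2=|\int\omega_{g_i}\wedge\bar\omega_{g_i}|$, the integral being over the modular curve, and let $u_{ij}=\#\cO_{K_{ij}}^\times/2$, which is prime to $p$. The Gross--Zagier formula of Yuan--Zhang--Zhang, in the explicit form of \cite[Thm.~1.5]{CST}, reads
\[
L'(g_i/K_{ij},1)=\frac{\|\omega_{g_i}\|^2}{u_{ij}^2\sqrt{|d_j/d_i|}}\cdot\frac{\hat h(y_{ij})}{\deg\pi_{ij}} .
\]
Applied to $02$ and $13$, it shows that each $L(g_i,s)$ vanishes to order at most one at $s=1$. All four pairs have sign $-1$. So $L'(g_i/K_{ij},1)=L_i^*L_j^*\neq0$ for all four, where $L_i^*$ is the leading coefficient of $L(g_i,s)$. In particular all $y_{ij}$ are nonzero.

For each of the two indices $i$ of Selmer rank one, fix an $\mathbb F$-basis $P_i$ of $\mathcal A_i(\Q)\otimes\Q$. Each pair contains exactly one such index, and $y_{ij}$ is a multiple of the corresponding point by some $t_{ij}\in\mathbb F^\times$. Put
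\[
R_{ij}=\frac{t_{ij}^2\deg\pi_i}{u_{ij}^2\deg\pi_{ij}}\in\mathbb F^\times .
\]

\emph{The analytic side.} We have $\|\omega_{g_i}\|^2=\Omega\deg\pi_i/|d_i|$, where $\Omega$ depends only on $\mathcal A$, its polarization and $\omega$. The Gross--Zagier formula therefore says that $R_{ij}=w_iw_j$. Here $w_i$ is $L_i^*\sqrt{|d_i|/\Omega}$, divided by $\hat h(P_i)$ when the rank is one. Thus
\begin{equation}\label{eq:R}
R_{01}R_{23}=w_0w_1w_2w_3=R_{02}R_{13}.
\end{equation}

\emph{The algebraic side.} Let $\Sigma$ consist of the places above $NQd_3$, and reduce \eqref{eq:det} modulo $\gamma-1$. The complex $C^\Sigma$ becomes the direct sum of the analogous complexes for $T_i$ and $T_j$ over $\Q$, compatibly with duality up to units. By \eqref{eq:bottom}, the valuation of $\kappa(\mathbf 1)\otimes\kappa(\mathbf 1)$ relative to the determinant is $2\val t_{ij}$, plus a term depending only on $i$, plus a term depending only on $j$.

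For $\ell\mid NQd_3$, the product of the $\cE_v(\mathbf 1)$ over $v\mid\ell$ is $P_\ell(g_i,\ell^{-1})P_\ell(g_j,\ell^{-1})$. By \eqref{eq:Einert} there is an extra factor $\varpi^{c_\ell(T_i)}$ when $\ell$ divides the discriminant of the Shimura curve. These extra factors cancel against those in $\fc_{T_i}(\pi_{ij})$. We obtain
\[
\val\cU_{ij}(g)(\mathbf 1)=\val R_{ij}+b_i+b_j
\]
for integers $b_0,\dots,b_3$. The proposition now follows from \eqref{eq:R}.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:split}, $\cU_{02}(f)$ and $\cU_{13}(f)$ have $\lambda$-invariant zero.

Suppose first that $f$ comes from a CM elliptic curve. Then $N^-=1$, $p$ splits in the CM field, and $\bar\rho$ is irreducible. Inertia at each $\ell\mid N$ acts through a group of order prime to $p$, so $\bar\rho$ has conductor $N$. Take a prime $q$ whose Frobenius acts as $\sigma_p$ on $\cK$ and on $\bar\rho$. By Ribet's level raising theorem \cite{Ri2}, after enlarging $\cO$ there is a form $f'$ of level $Nq$ with $a_q(f')=1$ and the same residual representation. It is a $1$-approximation to $f$ without complex multiplication. By the last assertion of Proposition~\ref{prop:compare}, replacing $f$ by $f'$ preserves the invariants of all four $\cU_{ij}$. So we may assume that $f$ has no complex multiplication.

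Take $m$ large enough for Proposition~\ref{prop:compare} to apply to the four pairs, and let $g$ be given by Proposition~\ref{prop:raise}. The four pairs $(g_i,K_{ij})$ are prepared. By Proposition~\ref{prop:RT}, each $\cU_{ij}(g)$ lies in $\Lambda$ and has $\mu$-invariant zero. By Proposition~\ref{prop:compare}, $\cU_{02}(g)$ and $\cU_{13}(g)$ have $\lambda$-invariant zero, so they are units. Proposition~\ref{prop:four} now gives
\[
\val\cU_{01}(g)(\mathbf 1)+\val\cU_{23}(g)(\mathbf 1)=0 .
\]
Both terms are nonnegative, so $\cU_{01}(g)$ is a unit. By Proposition~\ref{prop:compare}, the element $\cU(f,K)$ of $\Lambda[1/p]$ has $\mu=\lambda=0$. It is therefore a unit of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Take $\cO=\Z_p$. Homothety classes of lattices correspond to curves isogenous to $E$, up to isogenies of degree prime to $p$, and $F=F_{N^-}$. A distinguished lattice exists. This follows from Proposition~\ref{prop:prim} if $E$ has complex multiplication, and from Propositions~\ref{prop:compare} and~\ref{prop:raise} otherwise. Part (i) is then Lemma~\ref{lem:max}.

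Under the hypothesis of (ii) the pair is regular. So the Tate module $\pi(H)$ of the optimal quotient is distinguished, and it maximizes $F$. For this curve both $M_\infty$ and $S_\infty/\Lambda\kappa_\infty$ have $\mu$-invariant zero. By Theorem~A, $\fc(\pi)$ is a $p$-adic unit. If $E[p]$ is irreducible and $\pi:J_{N^+,N^-}\to E$ is not divisible by $p$, then $\pi(H)=T_pE$, which gives the last assertion.
\end{proof}

\end{document}
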